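\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\conv}{conv}

\title[A generation of convex polytopes]{A generation of convex polytopes by pistols and non intersecting paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Simplicial polytopes are generated from arrays similar to the pistols which count Genocchi numbers. It follows that, for fixed $d\geq4$, there are at least $(n!)^{d\lfloor d/2\rfloor-d+1-o(1)}$ labeled $d$-polytopes with $n$ vertices. The exponent $d^2$ in the upper bound of Goodman, Pollack and Alon therefore has the right order, whereas earlier constructions gave exponents linear in $d$. We also lower the upper bound for simplicial polytopes, and show that median Genocchi numbers count the triangulations of three-dimensional cyclic polytopes up to an exponential factor.
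\end{abstract}
\maketitle

\section{Introduction}
Two convex polytopes with vertices labeled by $[n]=\{1,\ldots,n\}$ have the same \emph{labeled type} if their faces have the same vertex sets. Let $P(n,d)$ be the number of labeled types of $d$-polytopes with $n$ vertices, and $S(n,d)$ the number of simplicial ones. Throughout, $d\geq4$ is fixed, $k=\lfloor d/2\rfloor$, and $n$ tends to infinity. Implied constants may depend on $d$.

In 1986 Goodman and Pollack~\cite{GP} and Alon~\cite{Al} showed that polytopes are rather few:
\begin{equation}\label{eq:old}
S(n,d)\leq P(n,d)\leq (n!)^{d^2+o(1)}.
\end{equation}
In the other direction, the constructions of Shemer~\cite{Sh}, Alon~\cite{Al} and Padrol~\cite{Pa} give the exponents $1/2$, about $d/4$, and $\lfloor d/2\rfloor$. The best earlier exponent known to us is $d-2$, due to Padrol, Philippe and Santos~\cite{PPS}. These results leave open whether the true exponent is linear in $d$, quadratic in $d$, or in between.

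Our aim is to show that it is quadratic. More precisely, we prove that
\begin{equation}\label{eq:new}
(n!)^{d(k-1)+1-o(1)}\leq S(n,d)\leq (n!)^{d(2k-1)+o(1)}.
\end{equation}
The first values of these exponents are compared in Table~\ref{tab}. The ratio of the two exponents in \eqref{eq:new} tends to $2$ as $d$ grows. We do not determine the exact exponent.

\begin{table}[h]
\begin{tabular}{l|ccccccc}
$d$&4&5&6&7&8&9&10\\ \hline
lower bound of \cite{PPS}&2&3&4&5&6&7&8\\
lower bound in \eqref{eq:new}&5&6&13&15&25&28&41\\
upper bound in \eqref{eq:new}&12&15&30&35&56&63&90\\
upper bound \eqref{eq:old}&16&25&36&49&64&81&100
\end{tabular}
\medskip
\caption{Exponents of $n!$ in the bounds}\label{tab}
\end{table}

Our arrays resemble the pistols in the Seidel generation of Genocchi numbers. A \emph{strict alternating pistol} on $[2n]$ is a sequence
$$p(1)\geq p(2)<p(3)\geq p(4)<\cdots\geq p(2n),\qquad p(2i-1),\,p(2i)\in[i].$$
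By Dumont and Viennot~\cite{DV}, these sequences are counted by the \emph{median Genocchi numbers} $H_{2n+1}=1,2,8,56,608,\ldots$ for $n\geq1$. Each index $i$ carries two entries, and in particular $H_{2n+1}\leq(n!)^2$. Zeng and Zhou~\cite{ZZ} weight a pistol by a power of $q$, whose exponent is its \emph{charge}, and read it as a family of non intersecting paths. They then run the argument of Gessel and Viennot~\cite{GV} while following the change of charge caused by a switch.

We work in the dual setting of simple polytopes. Almost every facet will carry $d(k-1)$ entries, read as $d$ non intersecting paths. The equation of the facet is given by determinants in $q$, and the change of charge under a switch gives the signs which prevent different facets from interfering. Our switch is simpler than that of \cite{ZZ}, since it only has to isolate a leading term.

Some of the geometric ingredients have precedents. Alon~\cite{Al} adds many independent vertices to a fixed polytope, each of them choosing one facet. The splitting of a point into close copies is used in \cite{PPS}. Regions of hyperplane arrangements are used in \cite{GP,Al} to produce many point configurations.

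Section 2 treats a three-dimensional model, in which each vertex carries two entries and the Genocchi numbers themselves give the order of growth. The later sections do not depend on it. In section 3 we study the paths and their determinants, and in section 4 we turn them into polytopes. The upper bound and a conjecture are in section 5.

\section{Pistols and triangulations}
A graph on a totally ordered vertex set is \emph{persistent} if:
\begin{enumerate}
\item consecutive vertices are adjacent;
\item whenever $\alpha<\beta<\gamma<\delta$ and $\alpha\gamma$, $\beta\delta$ are edges, $\alpha\delta$ is an edge;
\item two adjacent vertices which are not consecutive have a common neighbor between them.
\end{enumerate}
Let $T_n$ be the number of triangulations of the three-dimensional cyclic polytope with $n+2$ vertices. Froese and Renken proved that $T_n$ is the number of persistent graphs on $[n]$ \cite{FR1}, and that exactly $H_{2n+1}$ graphs on $[n]$ satisfy condition (2) \cite{FR2}. Hence $T_n\leq H_{2n+1}$, while \cite{PPS} gives $T_n\geq(n!)^{1-o(1)}$. To close this gap we let each vertex carry two entries, as in a pistol.

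\begin{prop}\label{prop:rec}
For all $m,s\geq1$ we have $T_{2m+s+2}\geq T_m^2\,(m/4)^{2s}$.
\end{prop}
\begin{proof}
Consider the mappings $p:\{0,\ldots,s+1\}\to[m]$ with $p(0)=p(s+1)=m$. Say that $p$ \emph{fits} a triangulation $H$ of the polygon $r_0r_1\ldots r_{s+1}$ if $p(c)\leq\min(p(i),p(j))$ whenever $r_ir_j$ is an edge of $H$ and $i<c<j$. Every $p$ fits some $H$: starting from $r_0r_{s+1}$, erect on each edge $r_ir_j$ with $j>i+1$ a triangle whose apex maximizes $p$ strictly between $i$ and $j$. (This is the usual Cartesian tree of $p$.) The polygon has at most $4^s$ triangulations, so we can fix $H$ which is fitted by at least $(m/4)^s$ mappings.

Take two such mappings $p,p'$ and the ordered vertex set
$$a_1<\cdots<a_m<r_0<\cdots<r_{s+1}<b_m<\cdots<b_1.$$
Put any persistent graph on the $a$'s, any persistent graph on the $b$'s, and $H$ on the $r$'s. Add all the edges $a_xb_y$, the edges $a_xr_i$ with $x\leq p(i)$, and the edges $r_ib_y$ with $y\leq p'(i)$. Different choices give different graphs, and (1) is clear.

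We check (2). It holds within each of the three blocks, and also when $\alpha=a_x$ and $\delta=b_y$. Let $\alpha=a_x$ and $\delta=r_j$.
\begin{itemize}
\item If $\beta=a_{x'}$, then $x<x'\leq p(j)$.
\item If $\beta=r_i$, then $\gamma=r_c$ with $i<c<j$, and $x\leq p(c)\leq p(j)$.
\end{itemize}
In both cases $a_xr_j$ is an edge. The case $\alpha=r_i$, $\delta=b_y$ is symmetric.

Condition (3) also holds within each block. For $a_xb_y$ the common neighbor is $r_0$, and for $a_xr_0$ with $x<m$ it is $a_{x+1}$. For $a_xr_{s+1}$ it is $r_0$. If $1\leq j\leq s$, then $H$ has a triangle $r_ir_jr_l$ with $i<j<l$. Thus $p(j)\leq p(i)$, and $r_i$ serves for every edge $a_xr_j$. The edges $r_ib_y$ are symmetric.
\end{proof}

\begin{thm}
With $c=2^{-18}$ we have $(cn)^{2n}\leq T_n\leq H_{2n+1}\leq(n!)^2$ for all $n\geq1$. In particular $\log T_n=2n\log n+O(n)$.
\end{thm}
\begin{proof}
Only the first inequality remains, and it is trivial for $n<9$. For $n\geq9$ take $m=\lfloor n/3\rfloor\geq n/4$ and $s=n-2m-2$. By induction and Proposition~\ref{prop:rec}, and since $m^4\leq4^{2n}$,
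\[
T_n\geq c^{4m}4^{-2s}m^{2n-4}\geq c^{4n/3}(n/64)^{2n}=(cn)^{2n}.\qedhere
\]
\end{proof}

\section{Non intersecting paths}
Put $h=k-1\geq1$, so that $d=2h+2$ or $d=2h+3$, and let $m>d$. A \emph{path} is a mapping $\gamma:[h]\to[m]$, drawn as the broken line through the points $(j,\gamma(j))$. Write $\gamma<\gamma'$ if $\gamma(j)<\gamma'(j)$ for all $j$. A \emph{configuration} is a family $\tau=(\gamma_1<\cdots<\gamma_d)$ of $d$ non intersecting paths. It is determined by its points, of which there are $d$ for each $j$. Hence there are $\binom md^h$ configurations.

Give the point $(j,i)$ the weight
$$t_{j,i}=q^{10^{(j-1)m+i}},$$
and attach to a path $\gamma$ the vector
$$
v(\gamma)=(v_0(\gamma),\ldots,v_{2h}(\gamma))
=\bigl(1,\ t_{1,\gamma(1)},\ t_{1,\gamma(1)}^2,\ \ldots,\ t_{h,\gamma(h)},\ t_{h,\gamma(h)}^2\bigr).
$$
The \emph{charges} of $\gamma$ are defined by $v_c(\gamma)=q^{\ch_c(\gamma)}$.

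\begin{lem}\label{lem:switch}
Let $\gamma_1<\cdots<\gamma_r$ and $0\leq c_1<\cdots<c_r\leq2h$. Then $\det(v_{c_b}(\gamma_a))_{a,b=1}^r$ is a monic polynomial in $q$ of degree $\sum_a\ch_{c_a}(\gamma_a)$.
\end{lem}
\begin{proof}
For $\gamma<\gamma'$ the differences $\delta_c=\ch_c(\gamma')-\ch_c(\gamma)$ increase strictly with $c$. Indeed $\delta_0=0$, $\delta_{2j}=2\delta_{2j-1}>0$, and
$$\delta_{2j}<2\cdot10^{jm}<9\cdot10^{jm+1}\leq\delta_{2j+1}\qquad(1\leq j<h).$$
The term of the determinant indexed by a permutation $\sigma$ is $\pm q^{f(\sigma)}$, where $f(\sigma)=\sum_a\ch_{c_{\sigma(a)}}(\gamma_a)$. Suppose that $a<a'$ and $\sigma(a)>\sigma(a')$. Switching these two values increases $f$ by $\delta_{c_{\sigma(a)}}-\delta_{c_{\sigma(a')}}>0$, the differences being those of $\gamma_a<\gamma_{a'}$. So the identity is the only permutation of maximal charge.
\end{proof}

For $x=(x_0,\ldots,x_{d-1})\in\R^d$, a path $\gamma$, and $y,y'\in\{0,1\}$, define
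\begin{equation}\label{eq:psi}
\psi_x(\gamma,y,y')=\sum_{c=0}^{2h}x_cv_c(\gamma)+x_{2h+1}\,y+x_{2h+2}\,y'+y\,v_1(\gamma).
\end{equation}
When $d$ is even, we always take $y'=0$ and omit the term $x_{2h+2}y'$. The equations $\psi_x(\gamma,y,y')=0$ in the unknown $x$ define a finite arrangement $\mathcal A$ of affine hyperplanes in $\R^d$. To a configuration $\tau$ we associate $d$ of them:
\begin{equation}\label{eq:sys}
\left\{\begin{array}{ll}
\psi_x(\gamma_a,0,0)=0&\text{for }1\leq a\leq2h,\\
\psi_x(\gamma_a,1,0)=0&\text{for }a=2h+1,\ 2h+2,\\
\psi_x(\gamma_d,0,1)=0&\text{if $d$ is odd.}
\end{array}\right.
\end{equation}

\begin{lem}\label{lem:vertex}
Let $q$ be large enough. For each configuration $\tau$ the system \eqref{eq:sys} has a unique solution $x(\tau)$, and $x_{2j}(\tau)<0$ for $1\leq j\leq h$. Different configurations have different solutions.
\end{lem}
\begin{proof}
Only finitely many nonzero polynomials in $q$ occur below. We take $q$ so large that each has the sign of its leading coefficient.

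Let $D_c$ be the minor obtained by deleting column $c$ from the matrix with rows $v(\gamma_1),\ldots,v(\gamma_{2h})$, and put
$$D(\gamma)=\det\bigl(v(\gamma_1),\ldots,v(\gamma_{2h}),v(\gamma)\bigr)=\sum_{c=0}^{2h}(-1)^cD_c\,v_c(\gamma).$$
By Lemma~\ref{lem:switch}, every $D_c$ is positive. So is $\Delta=D(\gamma_{2h+2})-D(\gamma_{2h+1})$, because both terms are monic and the first has the larger degree.

The first $2h$ equations are thus equivalent to $x_c=-\kappa(-1)^cD_c$ for $0\leq c\leq2h$, with $\kappa\in\R$. The remaining ones give
$$
\kappa=\frac{v_1(\gamma_{2h+2})-v_1(\gamma_{2h+1})}{\Delta}>0,\qquad
x_{2h+1}=\kappa D(\gamma_{2h+1})-v_1(\gamma_{2h+1}),
$$
and $x_{2h+2}=\kappa D(\gamma_d)$ if $d$ is odd. This proves uniqueness, and $x_{2j}=-\kappa D_{2j}<0$.

Now let $\gamma$ be a path through a point $(j,i)$ which does not belong to $\tau$, and regard the weights as indeterminates. By the above formulas, $\Delta\,\psi_{x(\tau)}(\gamma,y,y')$ is a polynomial of degree at most $4$ in each weight. Neither $\Delta$ nor $x(\tau)$ involves $t_{j,i}$, so the coefficient of $t_{j,i}^2$ is $\Delta\,x_{2j}(\tau)\neq0$. By the uniqueness of decimal expansions, distinct monomials of this polynomial become distinct powers of $q$. It therefore becomes a nonzero polynomial in $q$, and $\psi_{x(\tau)}(\gamma,y,y')\neq0$.

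Consequently, if $x(\tau')=x(\tau)$, every point of $\tau'$ belongs to $\tau$, and $\tau'=\tau$.
\end{proof}

For example, let $d=4$. A path is then a single point, and a configuration consists of four points of weights $t_1<t_2<t_3<t_4$. At a point of weight $t$, the values of $\psi_{x(\tau)}$ for $y=0$ and $y=1$ are
$$
-\frac{(t-t_1)(t-t_2)}{t_3+t_4-t_1-t_2}\qquad\text{and}\qquad-\frac{(t-t_3)(t-t_4)}{t_3+t_4-t_1-t_2}.
$$
They are positive on two intervals whose four ends are the four entries.

From now on $q$ is fixed as in Lemma~\ref{lem:vertex}.

\begin{prop}\label{prop:X}
There is a set $X\subset\R^d$ of $\binom md^h-1$ points, lying in different open regions of $\mathcal A$, such that each $x\in X$ satisfies $x_2<0$ and makes at least one value $\psi_x(\gamma,y,y')$ positive.
\end{prop}
\begin{proof}
Choose a linear form $\omega$ which is not constant on any line obtained by intersecting hyperplanes of $\mathcal A$. The hyperplanes \eqref{eq:sys} cut $\R^d$ into $2^d$ closed simplicial cones with apex $x(\tau)$. On one of them $\omega$ attains its minimum at the apex only. Choose a region of $\mathcal A$ inside this cone with $x(\tau)$ in its closure, and in this region a point so close to $x(\tau)$ that $x_2<0$.

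The region determines $x(\tau)$, as the only minimum of $\omega$ on its closure. By Lemma~\ref{lem:vertex} we have thus obtained $\binom md^h$ different regions. In at most one of them all the values of $\psi_x$ are negative, so it suffices to discard one point.
\end{proof}

\section{Pistols and simple polytopes}
By polarity, simplicial polytopes with $n$ vertices correspond to simple polytopes with $n$ facets. We obtain the latter by bending facets of a product.

Let $W\subset\R^{d-2}$ be a simple $(d-2)$-polytope, and let $A\subset\R^2$ be a convex polygon in which some pairwise non adjacent edges are \emph{marked}. For each marked edge $E$, choose an affine function $y_E$ on $\R^2$ with values $0$ and $1$ at the ends of $E$, and a finite set $\F_E$ of affine functions on $\R\times\R^{d-2}$. A \emph{site} is a pair $(y,w)$, where $y\in\{0,1\}$ and $w$ is a vertex of $W$. A function of $\F_E$ \emph{wins} at a site if it is strictly larger there than all the other functions of $\F_E$.

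\begin{lem}\label{lem:bend}
Suppose that, for each marked edge $E$, every site has a winner and every function of $\F_E$ wins at some site. Then there is a simple $d$-polytope with the following properties.
\begin{enumerate}
\item Its facets are indexed by the facets of $W$ and the unmarked edges of $A$ (\emph{old facets}), and by the pairs $(E,f)$ with $E$ marked and $f\in\F_E$ (\emph{new facets}).
\item For each unmarked edge $E'$ and each vertex $w$ of $W$, the old facet $E'$ and the $d-2$ old facets corresponding to $w$ meet in an edge $e(E',w)$.
\item The new facet $(E,f)$ meets $e(E',w)$ if and only if $E$ and $E'$ have a common end $\alpha$ and $f$ wins at $(y_E(\alpha),w)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\lambda_E(u)\geq0$ be the inequality of $A$ belonging to an edge $E$. In the description of the simple polytope $A\times W$, replace the inequality of each marked edge by the inequalities
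\begin{equation}\label{eq:bend}
\lambda_E(u)\geq\varepsilon f(y_E(u),w),\qquad f\in\F_E.
\end{equation}
For small $\varepsilon>0$ we get a polytope close to $A\times W$, in which all the unchanged inequalities still define facets.

The $d-1$ hyperplanes in (2) meet in the line spanned by $E'\times\{w\}$. The polytope cuts this line in a segment close to $E'\times\{w\}$. On this segment, the inequalities coming from edges disjoint from $E'$ are strict.

Let $E$ be a marked edge which shares the end $\alpha$ with $E'$, and use $\xi=\lambda_E(u)$ as a coordinate on the line. There $f(y_E(u),w)=f(y_E(\alpha),w)+c_f\xi$ for some constant $c_f$, so \eqref{eq:bend} reads
$$\xi\geq\frac{\varepsilon f(y_E(\alpha),w)}{1-\varepsilon c_f}.$$
For small $\varepsilon$ the winner gives a strictly larger bound than the other functions. Hence it is the only function of $\F_E$ whose hyperplane meets the segment. The meeting point is a vertex at which exactly $d$ inequalities are tight, so each of them defines a facet.

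This proves (1), (2) and (3). These properties survive a sufficiently small perturbation of all the hyperplanes, and a generic perturbation makes the polytope simple.
\end{proof}

We now choose $W$. Let $K\geq1$, and let $R$ be a large number. For $1\leq j\leq h$ let $B_j$ be the polygon, in a plane with coordinates $(a_j,b_j)$, whose vertices are the points of the parabola $b_j=a_j^2$ with
$$
\begin{array}{ll}
a_1=zR+t_{1,i}&(0\leq z\leq K,\ i\in[m]),\\
a_j=t_{j,i}&(2\leq j\leq h,\ i\in[m]).
\end{array}
$$
Put $W=B_1\times\cdots\times B_h$. If $d$ is odd, we add a factor $[0,1]$ with coordinate $y'$. A vertex of $W$ is then described by its \emph{zone} $z$, a path $\gamma$, and the value of $y'$.

For $x\in X$ and $z\in[K]$ define the affine function
\begin{align*}
f_{x,z}={}&x_0+x_1(a_1-zR)+x_2(b_1-2zRa_1+z^2R^2)\\
&+\sum_{j=2}^h(x_{2j-1}a_j+x_{2j}b_j)+(x_{2h+1}-zR)\,y+x_{2h+2}\,y'.
\end{align*}
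Comparing with \eqref{eq:psi}, we find that at a site of zone $z'$,
\begin{equation}\label{eq:zone}
f_{x,z}+ya_1=
\begin{cases}
\psi_x(\gamma,y,y')&\text{if }z'=z,\\
x_2(z'-z)^2R^2+O(R)&\text{if }z'\neq z.
\end{cases}
\end{equation}
Here $R\to\infty$ while $m$, $K$, $q$ and $X$ are fixed. Since $X$ is finite and $x_2<0$, we can fix $R$ so that the second value is always negative.

Finally take $N$ larger than $a_1$ at all vertices of $W$, and set
$$g_0=-Ny,\qquad g_1=-a_1-N(1-y).$$
At any site $(y,w)$ we have
\begin{equation}\label{eq:back}
g_{1-y}<g_y=-ya_1.
\end{equation}

Suppose that $A$ has $M$ marked edges. We call \emph{pistol} any mapping $p$ which assigns an element $p(E,z)\in X$ to each marked edge $E$ and each $z\in[K]$. As the elements of $X$ come from configurations, a pistol is an array with $dh$ entries in $[m]$ for each of the $MK$ pairs $(E,z)$. To $p$ we associate the sets
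$$\F_E=\{g_0,g_1\}\cup\{f_{p(E,z),z}:\ z\in[K]\}.$$

\begin{prop}\label{prop:count}
These sets satisfy the hypothesis of Lemma~\ref{lem:bend}. Let $n$ be the number of facets of the resulting polytopes, and $b$ the number of old facets. Then at most $4^nn^b$ pistols give polytopes of any one unlabeled combinatorial type.
\end{prop}
\begin{proof}
By \eqref{eq:zone} and \eqref{eq:back}, the winners are as follows.
\begin{itemize}
\item At a site of zone $0$, the winner is $g_y$.
\item At a site of zone $z\geq1$, the winner is $f_{p(E,z),z}$ if $\psi_{p(E,z)}(\gamma,y,y')>0$, and it is $g_y$ if this value is negative.
\end{itemize}
By Proposition~\ref{prop:X} the value is never zero, and each $f_{p(E,z),z}$ wins at least once. So the hypothesis holds.

Give the facets $(E,g_0)$ and $(E,g_1)$ these names, and give the facet of $f_{p(E,z),z}$ the name $(E,z)$. By Lemma~\ref{lem:bend}(3), the combinatorial type with all its facets named determines every winner. It therefore determines the region of $\mathcal A$ containing $p(E,z)$, and hence the pistol.

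It remains to count the possible namings of a given unlabeled type. There are at most $n^b$ ways to place the names of the old facets. The edges $e(E',w)$ are then known, and each new facet meets one of them. A new facet meeting $e(E',w)$ has at most four possible names: $E'$ has two ends, and at each end there are at most two possible winners. This leaves at most $4^n$ namings.
\end{proof}

\begin{thm}\label{thm:lower}
For fixed $d\geq4$, the number of unlabeled combinatorial types of simplicial $d$-polytopes with $n$ vertices is at least
$$n^{d(k-1)n}\,e^{-O(n\log\log n)}.$$
Moreover $P(n,d)\geq S(n,d)\geq(n!)^{d(k-1)+1-o(1)}$.
\end{thm}
\begin{proof}
Take $K=\lfloor\log n\rfloor$ and $m=\lfloor n/K^2\rfloor$. Then $W$ has
$$n_0=(K+h)m+2(d-2k)=O(n/\log n)$$
facets. Put $M=\lfloor(n-n_0)/(K+3)\rfloor$, and let $A$ have $n-n_0-M(K+1)$ edges. This number is at least $2M$, so we can mark $M$ pairwise non adjacent edges. Each marked edge is replaced by $K+2$ facets, so our polytopes have exactly $n$ facets. We also have
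$$b=n-M(K+2)=O(n/\log n),\qquad MK=n-O(n/\log n).$$
By Propositions~\ref{prop:X} and~\ref{prop:count}, the number of unlabeled types is at least
$$
\frac{1}{4^nn^b}\left(\binom md^h-1\right)^{MK}=n^{dhn}\,e^{-O(n\log\log n)}.
$$

An automorphism of a face lattice is determined by the image of one complete flag, and a simplicial $d$-polytope with $n$ vertices has at most $n^d$ complete flags. Each unlabeled type thus gives at least $n!/n^d$ labeled types.
\end{proof}

Together with \eqref{eq:old}, this answers the question of the introduction.

\begin{cor}
For every $d\geq4$, all limit points of the sequence $\log P(n,d)/(n\log n)$ lie between $(d-1)(d-2)/2$ and $d^2$.
\end{cor}

\section{An upper bound}
The bound \eqref{eq:old} records the orientations of all $(d+1)$-tuples of vertices. Most of them are not needed to find the facets. We select the useful ones by random sampling, a method due to Clarkson and Shor~\cite{CS}.

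Two classical results will be used. By the upper bound theorem~\cite{Mc}, a $d$-polytope with at most $n$ vertices has $O(n^k)$ facets. By Warren's theorem~\cite{Wa}, in the form given in \cite[Section 5]{Al2}, a list of $\mu\geq\ell$ real polynomials of degree at most $D$ in $\ell$ variables takes at most
\begin{equation}\label{eq:warren}
(8eD\mu/\ell)^\ell
\end{equation}
sign patterns in $\{-,0,+\}^\mu$.

\begin{thm}
For fixed $d\geq4$ we have
$$S(n,d)\leq n^{d(2k-1)n}\,e^{O(n\log\log n)}.$$
\end{thm}
\begin{proof}
Realize a labeled simplicial type by a vertex set $V$ such that the origin is interior to $\conv V$ and $V\cup\{0\}$ is in general position. For a $d$-subset $G\subset V$, let $u_G$ be the vector with $\langle u_G,v\rangle=1$ for all $v\in G$. Its coordinates are rational functions of bounded degree in the $dn$ coordinates of $V$. The set $G$ is a facet if and only if $\langle u_G,v\rangle\leq1$ for all $v\in V$.

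Put $L=\lceil(d+1)\log^2n\rceil$, and choose each vertex independently with probability $1/\log n$. At most $2n^d$ open half-spaces are bounded by hyperplanes spanned by $V$. One which contains more than $L$ vertices is missed with probability at most $n^{-d-1}$. Also, with probability at least $1/2$, at most $2n/\log n$ vertices are chosen. So for large $n$ there is a set $Q\subset V$ of size $O(n/\log n)$ which meets all such half-spaces containing more than $L$ vertices. After adding $d+1$ vertices, we may assume that the origin is interior to $\conv Q$. For every facet $F$ of $\conv Q$, the set
$$V_F=\{v\in V:\ \langle u_F,v\rangle\geq1\}$$
then has at most $L+d$ elements. We describe the type of $\conv V$ in three steps.

First we give the labels of $Q$ and the labeled type of $\conv Q$. By \eqref{eq:old} there are $e^{O(n)}$ possibilities.

Next we give all the sets $V_F$. They are determined by the signs of $O(n^{k+1})$ polynomials of bounded degree, which are known from the first step. By \eqref{eq:warren} with $\ell=dn$, there are at most $n^{dkn}e^{O(n)}$ possibilities.

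Finally, the polar of $\conv Q$ is a simple polytope with vertices $u_F$. Take its pulling triangulation for the lexicographic order of the sets $F$. This triangulation depends only on the labeled type. It has at most as many $d$-simplices as the polytope has complete flags, that is $O(n^k)$. For each of these simplices $\sigma$, let $V_\sigma$ be the union of the $d+1$ sets $V_F$ belonging to its vertices. By convexity,
$$\langle u,v\rangle<1\qquad\text{for }u\in\sigma,\ v\in V\setminus V_\sigma.$$
If $G$ is a facet of $\conv V$, then $u_G$ lies in the polar of $\conv Q$. It follows that $G$ is a facet if and only if there is a simplex $\sigma$ such that
$$G\subset V_\sigma,\qquad u_G\in\sigma,\qquad\langle u_G,v\rangle\leq1\quad\text{for all }v\in V_\sigma.$$
After clearing denominators, these conditions are decided by the signs of $O(n^kL^{d+1})$ polynomials of bounded degree, which are known from the first two steps. By \eqref{eq:warren} there are at most $n^{d(k-1)n}e^{O(n\log\log n)}$ possibilities. Multiplying the three numbers gives the result.
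\end{proof}

The last step alone contributes the exponent $d(k-1)$ of Theorem~\ref{thm:lower}, and we know of no family of polytopes which needs the full cost of both of the last two steps. We conjecture that the lower bound has the correct leading term, that is,
$$\limsup_{n\to\infty}\frac{\log S(n,d)}{n\log n}=\frac{d^2}{2}+o(d^2)\qquad(d\to\infty).$$

\end{document}
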